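\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}
\newcommand\proof{{\noindent\bf Proof.\ }}

\newcommand\sA{{\cal A}}
\newcommand\sB{{\cal B}}
\newcommand\sD{{\cal D}}
\newcommand\sG{{\cal G}}
\newcommand\sJ{{\cal J}}
\newcommand\sL{{\cal L}}
\newcommand\sM{{\cal M}}
\newcommand\sN{{\cal N}}
\newcommand\sO{{\cal O}}
\newcommand\sT{{\cal T}}
\newcommand\comp{{\mathbb C}}
\newcommand\bP{{\mathbb P}^2}
\newcommand\gon{\operatorname{gon}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Res{\operatorname{Res}}
\newcommand\rank{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
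\newtheorem{se}[theorem]{Setup}
\newtheorem{re}[theorem]{Remark}
\newenvironment{remark}{\begin{re}\em}{\end{re}}
\newenvironment{setup}{\begin{se}\em}{\end{se}}

\begin{document}
\title{Branched Coverings by Smooth Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $Y$ be a smooth connected complex projective curve of genus $g\ge 2$. We say that $Y$ is {\em dominated by a smooth plane curve} if there is a finite morphism $f:C\to Y$, where $C\subset\bP$ is a smooth curve of some degree $d$. Every hyperelliptic curve has this property, since $y^2=h(x_0,x_1)$ is a quotient of the smooth plane curve $x_2^{2g+2}=h(x_0,x_1)$. It is a natural problem to decide whether every curve has it, and if not, on how many moduli such curves can depend. The difficulty is that neither $d$ nor the degree $n$ of $f$ is bounded in terms of $g$, so that a count of parameters gives nothing.

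In this article we determine the number of moduli up to an additive constant. Theorem (\ref{mainTheorem}) shows that {\em the curves of genus $g$ dominated by smooth plane curves lie in a countable union of subvarieties of $M_g$ of dimension at most $2g+105$.} The hyperelliptic locus has dimension $2g-1$, so the coefficient $2$ is optimal. Theorem (\ref{generalTheorem}) shows that {\em a very general curve of genus $g\ge 40$ is not dominated by any smooth plane curve.} The constants $105$ and $40$ are what the method gives, and we do not claim that they are sharp.

The families of nearly maximal dimension have bounded gonality. Indeed, by Theorem (\ref{gonalityTheorem}), a family of dominated curves of gonality $\gamma$ has at most $\frac32g+O(g/\sqrt\gamma)$ moduli. We also obtain a restriction on each individual covering. By Corollary (\ref{asymptotic}), the ramification divisor of $f$ has degree $O(ng/\sqrt\gamma)$. Thus a smooth plane curve can cover a curve of large gonality only in an almost unramified way.

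The closest earlier work concerns pencils. To a linear series on a curve in a surface one associates a vector bundle on the surface \cite{La86}. Bogomolov's instability theorem, applied to this bundle, shows that a base point free pencil of degree less than $d^2/4$ on $C$ is cut out by plane curves of degree less than $d/2$; see \cite{La97} for this method, which goes back to Reider, and \cite{Se87} for related extension theorems. Lower bounds for the degree of a covering of one plane curve by another have recently been obtained from pencils in \cite[\S 20.1]{MC26} and \cite[\S 1]{SN26}. For a general $Y$, however, the pullback of a pencil of least degree can have degree slightly larger than $d^2/4$, and then Bogomolov's theorem does not apply to it. We know of no published bound for the number of moduli of $Y$.

We use the construction of \cite{La86}, but we apply it to deformations of $f$ as well as to functions on $Y$. For each divisor $D$ on $Y$ this gives a bundle on $\bP$, which we restrict to a general line. The second Chern class forces the restriction to be unbalanced. On the other hand, adding a general point $y$ to $D$ makes it more balanced. If the improvement is small, then the most positive part of the restriction produces a binary form depending on $y$, and hence a linear series of small degree on $Y$. Sections with a moving simple pole, which are what we use to vary $y$, also underlie the study of generic global generation by Landesman and Litt \cite{LL24}.

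In \S\ref{generalSection} we collect the facts about bundles on a line that we need. In \S\ref{bundleSection} we construct the bundles of a covering and prove the main estimate, Proposition (\ref{key}). In \S\ref{gonalitySection} we derive from it an upper and a lower bound for $d^2/n$. In \S\ref{moduliSection} we show that the two bounds are incompatible when $Y$ has too many moduli.

\tableofcontents

\section{General results on bundles over a line}\label{generalSection}
We work over $\comp$. The gonality of a curve $Y$ is denoted by $\gon(Y)$. We use the following classical results.
\begin{enumerate}
\item A curve of genus $g$ has gonality at most $\lfloor (g+3)/2\rfloor$, with equality for a general curve \cite{ACGH85}.
\item For $g\ge2$, the curves of gonality at most $k$ form a closed subset of $M_g$ of dimension at most $2g+2k-5$ \cite[Chapter XXI]{ACG11}.
\item (Grauert--M\"ulich) The restriction of a semistable bundle of rank two on $\bP$ to a general line is $\sO(b_1)\oplus\sO(b_2)$ with $|b_1-b_2|\le 1$ \cite[Chapter II, \S2]{OSS80}.
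\end{enumerate}

Let $\ell\subset\bP$ be a line, and set $S_j:=H^0(\ell,\sO(j))$. For a bundle $\sB=\bigoplus\sO(a_i)$ on $\ell$ we set
$$q(\sB):=\sum a_i^2 .$$
We write $\sB_{\ge a}$ for the sum of the summands of degree at least $a$. This subbundle is the image of $H^0(\sB(-a))\otimes\sO(a)\to\sB$, and so does not depend on the splitting. Recall that $\sB$ is nef if all $a_i\ge0$.

The first lemma is well known, cf.\ \cite{EF80}.

\begin{lemma}\label{chern}
For every vector bundle $\sG$ on $\bP$ and every line $\ell$, we have $2\ch_2(\sG)\le q(\sG|_\ell)$.
\end{lemma}

\proof Let $\sG|_\ell=\bigoplus\sO(a_i)$, and let $\sG_0:=\bigoplus\sO_{\bP}(a_i)$. The sequences $0\to\sG(s-1)\to\sG(s)\to\sG(s)|_\ell\to0$ give
$$h^0(\sG(t))\le\sum_{s\le t}h^0(\sG(s)|_\ell)=h^0(\sG_0(t)).$$
Hence $\chi(\sG(t))\le\chi(\sG_0(t))$ for $t\gg0$. The two bundles have the same rank and the same first Chern class, so Riemann--Roch gives $\ch_2(\sG)\le\ch_2(\sG_0)=\frac12\sum a_i^2$. \qed

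\begin{lemma}\label{log}
Let $C\subset\bP$ be a smooth curve of degree $d\ge4$, and let $\sD$ be the kernel of $T_{\bP}\to N_{C/\bP}$. For a general line $\ell$ we have $\sD^*|_\ell=\sO(b_1)\oplus\sO(b_2)$ with $b_1+b_2=d-3$ and $0\le b_i\le d/2$.
\end{lemma}

\proof The sheaf $\sD$ is locally free of rank two, with $c_1(\sD)=3-d$. Let $F$ be the equation of $C$ and let $F_0,F_1,F_2$ be its partial derivatives. A section of $\sD(t)$ is represented by forms $P_0,P_1,P_2$ of degree $t+1$ such that $F$ divides $\sum P_iF_i$. After subtracting a multiple of the Euler field we have $\sum P_iF_i=0$. Since the $F_i$ form a regular sequence, the $P_i$ vanish if $t+1<d-1$. So a line bundle contained in $\sD$ has degree at most $2-d$, and $\sD$ is stable. The Grauert--M\"ulich theorem now gives $(d-4)/2\le b_i\le(d-2)/2$. \qed

For $a\ge0$, the middle term of an extension of $\sO_\ell(a)$ by $\sO_\ell$ is
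$$\sO(\rho)\oplus\sO(a-\rho)$$
for a unique integer $\rho$ with $0\le\rho\le a/2$. We call $\rho$ the {\em rank} of the extension. It is zero only for the split extension. By Serre duality, the class of the extension is a linear form on $S_{a-2}$.

\begin{lemma}\label{drop}
Let $0\to\sO\to\sB^+\to\sB\to0$ be an exact sequence of bundles on $\ell$, with $\sB$ nef. Let $\phi:\sO(a)\to\sB$ be a homomorphism with $a\ge0$, and let $\rho$ be the rank of the pullback of the extension under $\phi$. Then
$$q(\sB)-q(\sB^+)\ge2\rho(a-\rho).$$
\end{lemma}

\proof Since $\sB$ is nef, $\sum_{\sigma\ge1}h^0(\sB(-\sigma))=\frac12(q(\sB)+\deg\sB)$. The same holds for $\sB^+$, which is nef of the same degree. Therefore
$$q(\sB)-q(\sB^+)=2\sum_{\sigma\ge1}\rank\bigl(H^0(\sB(-\sigma))\to H^1(\sO(-\sigma))\bigr).$$
The connecting maps of the pulled back extension factor through these maps. For that extension the same formula gives $a^2-\rho^2-(a-\rho)^2=2\rho(a-\rho)$. \qed

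The next lemma is where the gonality enters. It is Sylvester's theory of apolarity for binary forms (see \cite[\S1.3]{IK99}), carried out in a family.

\begin{lemma}\label{secant}
Let $p_1,\ldots,p_d$ be distinct points of $\ell$, and let $y_1,\ldots,y_d$ be distinct points of a smooth connected projective curve $Y$. Let $\sL$ be a line bundle on $Y$, let $\delta\ge\max(0,\deg\sL)$, and let $2\le a\le d$. Let
$$\lambda:S_{a-2}\to H^0(Y,\sL(y_1+\cdots+y_d))$$
be a linear map. For $y\in Y$, denote by $\lambda_y\in S_{a-2}^*$ its value at $y$, which is defined up to a nonzero scalar. Assume that $\lambda_{y_i}$ is a nonzero multiple of evaluation at $p_i$, for every $i$. If $\rho$ is the rank of the extension with class $\lambda_y$ for general $y$, then
$$\gon(Y)\,(a-2\rho)\le d+\rho\delta .$$
\end{lemma}

\proof Since $\lambda\ne0$ we have $\rho\ge1$, and we may assume that $2\rho<a$. For general $y$, let $\kappa_y\in S_\rho$ be the composite
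$$\sO(a-\rho)\to\sO(\rho)\oplus\sO(a-\rho)\to\sO(a).$$
It is not zero, because $\sO(a-\rho)$ has no nonzero map to $\sO$. After twisting by $\sO(-\sigma)$, the connecting map of the extension is
$$S_{a-\sigma}\to S_{\sigma-2}^*,\qquad s\mapsto(s'\mapsto\lambda_y(ss')),$$
and its kernel is the image of $H^0(\sO(\rho-\sigma)\oplus\sO(a-\rho-\sigma))$.

First take $\sigma=a-\rho$. Then the kernel is $\comp\kappa_y$. So the forms $\kappa_y$ are the general fibers of a line subbundle $\sJ^*\subset S_\rho\otimes\sO_Y$. Suppose that $\comp\kappa_y=\comp\kappa$ is independent of $y$. Then $\lambda$ vanishes on $\kappa S_{a-\rho-2}$. Evaluating at $y_i$ gives $\kappa(p_i)=0$ for all $i$, which is impossible since $\rho<d$. Hence $\sJ$ is spanned and nontrivial, and
$$\deg\sJ\ge\gon(Y).$$

Now take $\sigma=\rho+1$. The connecting maps are the fibers of a map
$$\mu:S_{a-\rho-1}\otimes\sO_Y\to S_{\rho-1}^*\otimes\sL(y_1+\cdots+y_d).$$
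Its kernel at a general $y$ is $\kappa_yS_{a-2\rho-1}$. Multiplication by a nonzero form is injective, so $\sJ^*\otimes S_{a-2\rho-1}$ is a subbundle of the source of $\mu$, and it must be the kernel of $\mu$. The image of $\mu$ therefore has rank $\rho$ and degree $(a-2\rho)\deg\sJ$.

At $y_i$ the map $\mu$ has rank one. So its image is contained in a subsheaf of the target which contains $S_{\rho-1}^*\otimes\sL$ with colength $d$. This subsheaf has rank $\rho$ and degree at most $\rho\delta+d$, and the lemma follows. \qed

\section{The bundles of a covering}\label{bundleSection}
In this section and the next, $f:C\to Y$ is a finite morphism of degree $n$ from a smooth curve $C\subset\bP$ of degree $d$ onto a smooth curve $Y$ of genus $g\ge2$. In particular $d\ge4$. The images under $f$ of the line sections of $C$ move in a linear system on $Y$, so that
\begin{equation}\label{gonBound}
\gon(Y)\le d .
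\end{equation}
We treat two cases at once. The first measures functions on $Y$, and the second measures deformations of $f$.

\begin{setup}\label{setup}
Let $\sA$, $\sM$ and $\sN$ be the bundles on $\bP$, $Y$ and $C$ given by one of the following.
\begin{enumerate}
\item[(I)] $\sA=\sO_{\bP}$, $\sM=\sO_Y$, and $\sN=\sO_C$.
\item[(II)] $\sA=T_{\bP}$, $\sM=T_Y$, and $\sN=(T_{\bP}|_C\oplus f^*T_Y)/T_C$ is the normal bundle of the graph of $f$ in $\bP\times Y$.
\end{enumerate}
In both cases there is a natural map $\sA|_C\to\sN$, which is an isomorphism away from the ramification points of $f$. There is also an exact sequence
$$0\to f^*\sM\to\sN\to\sN'\to0,$$
with $\sN'=0$ in case (I) and $\sN'=N_{C/\bP}$ in case (II). We denote by $c$ the rank of the induced map
$$\iota:H^1(Y,\sM)\to H^1(C,\sN).$$
\end{setup}

The Serre dual of $\iota$ is the map $\tr:H^0(C,\sN^*\otimes\omega_C)\to H^0(Y,\sM^*\otimes\omega_Y)$ given by restriction to $f^*\sM$ followed by the trace of $f$. We use the same symbol for forms with poles.

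Let $D$ be a reduced divisor on $Y$, possibly empty. Let
$$\sN_D:=\sN+f^*\sM(D),$$
the sum being taken in the sheaf of rational sections of $\sN$. Then
$$\sN_D/\sN=f^*(\sM(D)/\sM),\qquad \sN_D/f^*\sM(D)=\sN' .$$
Let $\Pi_D:=H^0(Y,\sM(D)/\sM)$ be the space of polar parts along $D$. Let $U_D\subset H^0(C,\sN_D)$ consist of the sections whose polar part is the pullback of an element of $\Pi_D$. We have an exact sequence
\begin{equation}\label{polar}
0\to H^0(C,\sN)\to U_D\to\Pi_D\to H^1(C,\sN),
\end{equation}
in which the last map factors through $\iota$.

\begin{lemma}\label{newSection}
If $D$ is general of degree at least $c$, then for every $y\notin D$ we have $U_{D+y}=U_D\oplus\comp v_y$, where $v_y$ has a nonzero polar part over $y$.
\end{lemma}

\proof The image of $\tr$ has dimension $c$, so none of its nonzero elements vanishes on $D$. Dually, $\Pi_D$ maps onto the image of $\iota$. Now compare (\ref{polar}) for $D$ and for $D+y$. \qed

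We define sheaves $\sG_D\subset\sT_D$ on $\bP$ by
\begin{eqnarray*}
\sG_D&:=&\ker\bigl(\sA\oplus(U_D\otimes\sO_{\bP})\to\sN_D\bigr),\\
\sT_D&:=&\ker\bigl(\sA\oplus(U_D\otimes\sO_{\bP})\to\sN'\bigr).
\end{eqnarray*}
They are locally free, since the images of the two maps are vector bundles on $C$.

\begin{lemma}\label{ch2}
Let $k=\deg D$. Then $2\ch_2(\sG_D)\ge d^2-2nk$ in case {\rm(I)}, and $2\ch_2(\sG_D)\ge2n(2g-2-k)$ in case {\rm(II)}.
\end{lemma}

\proof The image of $\sA\oplus(U_D\otimes\sO_{\bP})$ in $\sN_D$ has the same rank $e$ as $\sA$, and its degree is at most $\deg\sN+nk$. A bundle of rank $e$ and degree $m$ on $C$, regarded as a sheaf on $\bP$, has $\ch_2=m-ed^2/2$. Hence
$$\ch_2(\sG_D)\ge\ch_2(\sA)+\frac{ed^2}2-\deg\sN-nk .$$
In case (I) this is the claim. In case (II) we have $e=2$, $\ch_2(\sA)=3/2$ and $\deg\sN=d^2-n(2g-2)$. \qed

Fix a countable field over which $C\subset\bP$ and $f$ are defined. Choose a line $\ell$ and points $z_1,z_2,\ldots$ of $Y$ which are generic and independent over this field. Thus each of them is general with respect to anything defined in terms of the others. Set $D_k:=z_1+\cdots+z_k$.

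The line $\ell$ meets $C$ transversally in a set $P=\{p_1,\ldots,p_d\}$ which contains no ramification point of $f$. The points $y_i:=f(p_i)$ are different from the $z_j$. They are also distinct, because the lines joining two points of a fiber of $f$ form a family of dimension at most one.

For $D$ disjoint from the $y_i$, restriction to $\ell$ gives an exact sequence
\begin{equation}\label{onLine}
0\to\sG_D|_\ell\to\sA|_\ell\oplus(U_D\otimes\sO_\ell)\to\bigoplus_{i=1}^d\sN_{p_i}\to0,
\end{equation}
where $\sN_{p_i}$ is the fiber of $\sN$ at $p_i$. We set
$$\sB_D:=\sG_D^*|_\ell,\qquad \sB'_D:=\sT_D^*|_\ell\subset\sB_D .$$
A section of $\sB_D$ near $p_i$ is a section of $(\sA|_\ell\oplus(U_D\otimes\sO_\ell))^*$ with at most a simple pole at $p_i$, whose polar coefficient factors through $\sN_{p_i}$. It belongs to $\sB'_D$ exactly when this coefficient vanishes on the line $(f^*\sM)_{p_i}\subset\sN_{p_i}$. In particular, $\sB_D/\sB_D'$ has length one at each $p_i$.

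\begin{definition}
{\rm We set $x_k:=q(\sB_{D_k})/d^2$. We denote by $a(k)$ the largest integer $a$ such that $(\sB_{D_k})_{\ge a}$ is not contained in $\sB'_{D_k}$.}
\end{definition}

\begin{lemma}\label{shape}
Write $\sB=\sB_{D_k}$, $\sB'=\sB'_{D_k}$ and $a=a(k)$.
\begin{enumerate}
\item The bundle $\sB$ is nef, and $0\le a\le d$.
\item In case {\rm(I)} we have $x_k\le a/d$. In case {\rm(II)} we have
$$x_k\le\max\Bigl(\frac{2a}d,\ \frac ad+\frac12\Bigr).$$
\item There is a homomorphism $\phi:\sO_\ell(a)\to\sB$ whose composite with $\sB\to\sB/\sB'$ is nonzero at every $p_i$.
\end{enumerate}
\end{lemma}

\proof In case (I) the bundle $\sB'$ is trivial and $\deg\sB=d$. In case (II) we have $\deg\sB=2d-3$, and an exact sequence
$$0\to U_{D_k}^*\otimes\sO_\ell\to\sB'\to\sD^*|_\ell\to0 .$$
By Lemma (\ref{log}), $\sB'$ then has degree $d-3$, and its summands have degrees between $0$ and $d/2$.

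In both cases $\sB$ contains the nef bundle $\sB'$ of the same rank, so it is nef. It is contained in $(\sA^*|_\ell\oplus(U_{D_k}^*\otimes\sO_\ell))(d)$, so its summands have degree at most $d$. This proves (1).

By the definition of $a$, the subbundle $\sB_{\ge a+1}$ is contained in $\sB'$. In case (I) it is therefore zero, and $q(\sB)\le ad$. In case (II) it is zero if $a\ge d/2$, and then $q(\sB)\le2ad$. If $a<d/2$, let $s$ be its degree. Its summands have degree at most $d/2$, and $s\le d$ because $\sB'$ is nef. Thus
$$q(\sB)\le\frac{sd}2+a(2d-s)\le\frac{d^2}2+ad .$$
This proves (2).

For (3), keep $D_k$ fixed and move the line. Let $\Omega$ be a dense open set of lines $\ell'$ which are transverse to $C$, avoid the ramification points and $f^{-1}(D_k)$, and on which $\sG^*_{D_k}$ has its generic splitting type. Over $\Omega$ the subbundles $(\sG_{D_k}^*|_{\ell'})_{\ge a}$ form a subbundle on the universal line. The pairs $(\ell',p)$ with $\ell'\in\Omega$ and $p\in\ell'\cap C$ form an irreducible surface. The condition that this subbundle is not contained in $\sT_{D_k}^*|_{\ell'}$ at $p$ is open on the surface, and it is satisfied by some pair $(\ell,p_i)$. So it fails on at most a curve. As $\ell$ is general, it holds for all the pairs $(\ell,p_i)$. Finally, $\sB_{\ge a}(-a)$ is spanned, so a general section of it gives $\phi$. \qed

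We come to the main estimate.

\begin{proposition}\label{key}
Let $k\ge c$. Then $x_{k+1}\le x_k$. Assume further that $a:=a(k)\ge2$, and let $\gamma,\delta,\beta$ be real numbers with
$$0<\gamma\le\gon(Y),\qquad\delta\ge\max\bigl(0,\deg(\sM^*\otimes\omega_Y)-k\bigr),\qquad 0\le\beta\le\frac{\gamma-d/a}{\delta+2\gamma}.$$
Then
$$x_k-x_{k+1}\ge2\beta(1-\beta)\,\frac{a^2}{d^2}.$$
\end{proposition}

\proof Write $D=D_k$, and let $y$ be a point of $Y$ outside $D$ and different from the $y_i$. Let
$$\partial:\bigoplus_i\sN_{p_i}\to H^1(\ell,\sG_D|_\ell)$$
be the connecting map of (\ref{onLine}). By Lemma (\ref{newSection}), $\sG_{D+y}|_\ell$ is an extension of $\sO_\ell$ by $\sG_D|_\ell$, with class $\pm\partial(v_y|_P)$. Dualizing gives
\begin{equation}\label{ext}
0\to\sO_\ell\to\sB_{D+y}\to\sB_D\to0 .
\end{equation}
Taking $y=z_{k+1}$, Lemma (\ref{drop}) shows that $x_{k+1}\le x_k$.

Now let $a\ge2$, and choose $\phi$ as in Lemma (\ref{shape}), defined over the algebraic closure of the field of definition of $\ell$ and $D$. We shall show that the pullbacks of (\ref{ext}) under $\phi$ form a family of the kind considered in Lemma (\ref{secant}).

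Identify $S_{a-2}$ with $H^0(\ell,\sO(a)\otimes\omega_\ell)$. For $s\in S_{a-2}$, the section $\phi(s)$ of $\sB_D\otimes\omega_\ell$ is a vector valued form on $\ell$ with at most simple poles on $P$. Its residue at $p_i$ is an element $\psi_i(s)\in\sN_{p_i}^*$. By the choice of $\phi$,
\begin{equation}\label{tangential}
\psi_i(s)\hbox{ vanishes on }(f^*\sM)_{p_i}\quad\hbox{if and only if}\quad s(p_i)=0 .
\end{equation}
For a rational section $v$ of $\sN$ which is regular on $P$, put
$$\psi_s(v):=\sum_i\psi_i(s)(v(p_i)).$$
Up to sign, this is the Serre duality pairing of $\phi(s)$ with $\partial(v|_P)$. It follows that $\psi_s$ vanishes on $U_D$, and that the pullback of (\ref{ext}) under $\phi$ has class $s\mapsto\pm\psi_s(v_y)$.

We now pass from $\ell$ to $C$. Consider the exact sequence
$$H^0(C,\sN^*\otimes\omega_C(P))\to\bigoplus_i\sN_{p_i}^*\to H^0(C,\sN)^*.$$
Since $\psi_s$ vanishes on $H^0(C,\sN)\subset U_D$, there is a section $\eta_s$ of $\sN^*\otimes\omega_C(P)$ with residues $\psi_i(s)$. Let $v\in U_{D+y}$ have polar part $f^*\pi$. The residue theorem for the form $\langle\eta_s,v\rangle$ on $C$ gives
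\begin{equation}\label{residue}
\psi_s(v)=-\sum_{z\in D+y}\Res_z(\pi\cdot\tr\eta_s).
\end{equation}
In particular, the linear form $\pi\mapsto\sum_{z\in D}\Res_z(\pi\cdot\tr\eta_s)$ on $\Pi_D$ vanishes on the image of $U_D$. By (\ref{polar}) it is induced by a linear form on $H^1(C,\sN)$, that is, by an element of $H^0(C,\sN^*\otimes\omega_C)$. Subtracting this element from $\eta_s$, we may assume that $\tr\eta_s$ vanishes on $D$. We make these choices for a basis of $S_{a-2}$ and extend linearly.

With $\sL:=\sM^*\otimes\omega_Y(-D)$ we obtain a linear map
$$\lambda:S_{a-2}\to H^0(Y,\sL(y_1+\cdots+y_d)),\qquad\lambda(s):=\tr\eta_s .$$
The point $p_i$ is the only point of $P$ over $y_i$. So the residue of $\lambda(s)$ at $y_i$ is the restriction of $\psi_i(s)$ to $(f^*\sM)_{p_i}=\sM_{y_i}$. By (\ref{tangential}), $\lambda_{y_i}$ is a nonzero multiple of evaluation at $p_i$. Moreover, for $v=v_y$ only the point $y$ contributes to (\ref{residue}). Hence $\lambda_y$ is, up to a nonzero scalar, the class of the pullback of (\ref{ext}) under $\phi$.

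Let $\rho$ be the rank of this pullback for $y=z_{k+1}$, which is its rank for general $y$. Lemma (\ref{secant}) gives $\gamma(a-2\rho)\le d+\rho\delta$, and therefore
$$\beta\le\frac{\gamma-d/a}{\delta+2\gamma}\le\frac\rho a\le\frac12 .$$
By Lemma (\ref{drop}), $d^2(x_k-x_{k+1})\ge2\rho(a-\rho)\ge2\beta(1-\beta)a^2$. \qed

\section{Coverings of curves of large gonality}\label{gonalitySection}
We now iterate Proposition (\ref{key}) and compare the outcome with Lemmas (\ref{chern}) and (\ref{ch2}). Case (I) gives an upper bound for $d^2/n$, valid for every covering.

\begin{theorem}\label{upper}
Let $u,\gamma,\beta$ be real numbers and let $w$ be an integer such that
$$1<u<\gamma\le\gon(Y),\qquad0<\beta\le\frac{\gamma-u}{g-2+2\gamma},\qquad2\beta(1-\beta)w\ge u-1 .$$
Then
$$\frac{d^2}n\le\frac{2u}{u-1}\,(g+w).$$
\end{theorem}

\proof We use case (I), in which $c\le g$. By Lemmas (\ref{chern}) and (\ref{ch2}),
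$$x_{g+w}\ge1-\frac{2n(g+w)}{d^2}.$$
So it suffices to show that $x_{g+w}\le1/u$. Suppose not. Then $x_k>1/u$ for $g\le k\le g+w$. Lemma (\ref{shape}) gives $a(k)\ge x_kd>d/u$, and hence $a(k)\ge2$ by (\ref{gonBound}). Thus Proposition (\ref{key}) applies with $\delta=g-2$, and for $g\le k<g+w$ we get
$$\frac1{x_{k+1}}-\frac1{x_k}\ge\frac{x_k-x_{k+1}}{x_k^2}\ge2\beta(1-\beta).$$
Since $x_g\le1$, summation gives $1/x_{g+w}\ge u$, a contradiction. \qed

Case (II) gives a lower bound, provided that $c$ is not too large. {\em From now on, $c$ always denotes the rank of $H^1(Y,T_Y)\to H^1(C,\sN)$ in case {\rm(II)}.}

\begin{theorem}\label{lower}
Let $u,\gamma,\beta$ be real numbers and let $k_0,w$ be integers such that $c\le k_0\le4g-4$ and
$$2\le u<\gamma\le\gon(Y),\qquad0<\beta\le\frac{\gamma-u}{4g-4-k_0+2\gamma},\qquad2\beta(1-\beta)w\ge u .$$
Then
$$2(2g-2-k_0-w)\le\Bigl(\frac12+\frac1u\Bigr)\frac{d^2}n .$$
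\end{theorem}

\proof Put $x_*:=\frac12+\frac1u$, so that $x_*\le1$. By Lemmas (\ref{chern}) and (\ref{ch2}) it suffices to show that $x_{k_0+w}\le x_*$. Suppose not. Then $x_*<x_k\le2$ for $k_0\le k\le k_0+w$.

The function $A(x):=\min(x/2,\,x-\frac12)$ is increasing, and $A(x_*)=1/u$. Lemma (\ref{shape}) gives $a(k)/d\ge A(x_k)>1/u$, and hence $a(k)\ge2$ by (\ref{gonBound}). Thus Proposition (\ref{key}) applies with $\delta=4g-4-k_0$, and for $k_0\le k<k_0+w$ we get
$$\int_{x_{k+1}}^{x_k}\frac{dx}{A(x)^2}\ge\frac{x_k-x_{k+1}}{A(x_k)^2}\ge2\beta(1-\beta).$$
Summation leads to the contradiction
$$u\le2\beta(1-\beta)w<\int_{x_*}^2\frac{dx}{A(x)^2}=\int_{x_*}^1\frac{dx}{(x-\frac12)^2}+\int_1^2\frac{4\,dx}{x^2}=(u-2)+2 .$$
\qed

\begin{remark}\label{choiceOfW}
In both theorems $\beta<\frac12$, so that $\frac1{\beta(1-\beta)}=\frac1\beta+\frac1{1-\beta}\le\frac1\beta+2$. The least admissible $w$ therefore satisfies
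$$w\le\frac{u-1}{2\beta}+u\quad\hbox{in Theorem (\ref{upper})},\qquad w\le\frac u{2\beta}+u+1\quad\hbox{in Theorem (\ref{lower})}.$$
\end{remark}

\begin{corollary}\label{asymptotic}
There is an absolute constant $K$ such that, with $\gamma=\gon(Y)$,
$$\frac{d^2}n\le2g+\frac{Kg}{\sqrt\gamma}\qquad\hbox{and}\qquad c\ge\frac32g-\frac{Kg}{\sqrt\gamma}.$$
In particular, the ramification divisor of $f$ has degree at most $n(2+Kg/\sqrt\gamma)$.
\end{corollary}

\proof Assume first that $\gamma\ge4$. Take $u=\sqrt\gamma$, $k_0=c$, and the largest admissible $\beta$ in each theorem. Since $\gamma\le(g+3)/2$ we have $1/\beta=O(g/\gamma)$, and so $w=O(g/\sqrt\gamma)$ by Remark (\ref{choiceOfW}). Theorem (\ref{upper}) gives the first inequality. Theorem (\ref{lower}) then gives $2(2g-c)\le g+O(g/\sqrt\gamma)$, which is the second.

If $\gamma\le3$, the first inequality follows from Theorem (\ref{upper}) with $u=3/2$, and the second is trivial for large $K$. Finally, the ramification divisor has degree $d(d-3)-n(2g-2)$. \qed

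\section{Coverings of curves with many moduli}\label{moduliSection}
Let $g\ge2$.

\begin{definition}
{\rm An irreducible closed subvariety $V\subset M_g$ is {\em plane dominated} if the points of $V$ which correspond to curves dominated by smooth plane curves are not contained in a countable union of proper closed subsets of $V$.}
\end{definition}

\begin{lemma}\label{deform}
\begin{enumerate}
\item The curves of genus $g$ dominated by smooth plane curves lie in a countable union of plane dominated subvarieties of $M_g$.
\item Let $V$ be plane dominated, and let $V^0\subset V$ be a dense open subset. Then there is a covering $f:C\to Y$ by a smooth plane curve with $[Y]\in V^0$ and $c\le3g-3-\dim V$.
\end{enumerate}
\end{lemma}

\proof Using the spaces of smooth plane curves, the Hilbert scheme of tricanonical curves of genus $g$, and the relative schemes of morphisms, we see that all the coverings in question are parameterized by countably many irreducible varieties. The closures of their images in $M_g$ give (1).

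In the situation of (2), one of these varieties contains a smooth irreducible locally closed subvariety $B$ which maps dominantly to $V^0$. Over $B$ we have smooth families ${\cal C}\subset\bP\times B$ and ${\c{}}{\cal Y}\to B$, and a $B$-morphism ${\cal C}\to{\cal Y}$. Let $f:C\to Y$ be the fiber over a general point $b$. By generic smoothness, the Kodaira--Spencer map $T_bB\to H^1(Y,T_Y)$ has rank at least $\dim V$.

Embed ${\cal C}$ in $\bP\times{\cal Y}$ as a graph. The sequence of normal bundles
$$0\to\sN\to N_{C/\bP\times{\cal Y}}\to T_bB\otimes\sO_C\to0$$
is split by the subbundle $N_{C/{\cal C}}$. Its connecting map $T_bB\to H^1(C,\sN)$ is the Kodaira--Spencer map followed by $\iota$. So the kernel of $\iota$ has dimension at least $\dim V$. \qed

Together with Corollary (\ref{asymptotic}), this gives the following at once.

\begin{theorem}\label{gonalityTheorem}
Let $V\subset M_g$ be plane dominated, and let $\gamma$ be the gonality of its general member. Then
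$$\dim V\le\frac32g+\frac{Kg}{\sqrt\gamma},$$
where $K$ is an absolute constant.
\end{theorem}

A family of dimension much larger than $2g$ cannot have small gonality. This leads to our main result.

\begin{theorem}\label{mainTheorem}
Every plane dominated subvariety $V\subset M_g$ satisfies
$$\dim V\le2g+105 .$$
Thus the curves of genus $g$ dominated by smooth plane curves lie in a countable union of subvarieties of $M_g$ of dimension at most $2g+105$.
\end{theorem}

\proof Suppose that $\dim V\ge2g+106$. Then $g\ge109$. The curves of gonality at most $55$ form a closed set of dimension at most $2g+105$. So Lemma (\ref{deform}) gives a covering with
$$\gon(Y)\ge56,\qquad c\le g-109 .$$
Put $\gamma=56$ and $G=g-2+2\gamma=g+110$.

We apply Theorem (\ref{upper}) with $u=10$ and $\beta=46/G$. By Remark (\ref{choiceOfW}) we can take $w\le\frac9{92}G+10$. Hence $g+w\le\frac{101}{92}G-100$, and
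$$\frac{d^2}n\le\frac{20}9\Bigl(\frac{101}{92}G-100\Bigr)<2.44\,G-200 .$$

Next we apply Theorem (\ref{lower}) with $k_0=g-109$ and $u=6$. Since
$$4g-4-k_0+2\gamma=3g+217\le3G,$$
we can take $\beta=50/(3G)$ and $w\le\frac9{50}G+7$. As $2g-2-k_0=G-3$, we get $2(\frac{41}{50}G-10)\le\frac23\cdot\frac{d^2}n$, that is,
$$\frac{d^2}n\ge2.46\,G-30 .$$
The two estimates contradict each other. The last assertion follows from Lemma (\ref{deform}). \qed

For $V=M_g$ the same argument works in smaller genus, because the gonality is then as large as possible and $c=0$.

\begin{theorem}\label{generalTheorem}
A very general curve of genus $g\ge40$ is not dominated by any smooth plane curve.
\end{theorem}

\proof Otherwise $M_g$ is plane dominated, and Lemma (\ref{deform}) gives a covering with $c=0$ and $\gon(Y)\ge\gamma:=\frac g2+1$.

In Theorem (\ref{upper}) take $u=4$. We have
$$\frac{\gamma-u}{g-2+2\gamma}=\frac14-\frac3{2g}\ge\frac{17}{80}.$$
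With $\beta=\frac{17}{80}$ we have $2\beta(1-\beta)>\frac13$, so $w=9$ is admissible. Thus $d^2/n\le\frac83(g+9)$.

In Theorem (\ref{lower}) take $k_0=0$ and $u=3$. We have
$$\frac{\gamma-u}{4g-4+2\gamma}\ge\frac1{10}-\frac2{5g}\ge\frac9{100}.$$
With $\beta=\frac9{100}$ we have $2\beta(1-\beta)=0.1638$, so $w=19$ is admissible. Thus
$$2(2g-21)\le\frac56\cdot\frac{d^2}n\le\frac{20}9(g+9).$$
This means that $16g\le558$, which is false. \qed

\begin{remark}
Let $h(x_0,x_1)$ be a squarefree binary form of degree $2g+2$. The plane curve $x_2^{2g+2}=h(x_0,x_1)$ is smooth, and $y=x_2^{g+1}$ maps it onto the curve $y^2=h(x_0,x_1)$. So the hyperelliptic locus is plane dominated. By Theorem (\ref{mainTheorem}), the largest dimension of a plane dominated subvariety of $M_g$ therefore lies between $2g-1$ and $2g+105$, for every $g\ge2$. The example also shows that the term involving $\gamma$ cannot be omitted from Theorem (\ref{gonalityTheorem}).
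\end{remark}

Every curve of genus $2$ or $3$ is hyperelliptic or a smooth plane quartic, and so is dominated by a smooth plane curve. Our estimates leave the following open.

\begin{problem}
Is a very general curve of genus $g$, with $4\le g\le39$, ever dominated by a smooth plane curve? For large $g$, is the hyperelliptic locus the plane dominated subvariety of $M_g$ of largest dimension?
\end{problem}

\end{document}
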